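# The inverse problem for Ruelle resonances of Anosov diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the possible Ruelle spectra of $C^\infty$ area-preserving Anosov diffeomorphisms of $\mathbb T^2$. Every conjugation-invariant sequence in the punctured open unit disc that is finite or tends to zero occurs, in every hyperbolic homotopy class. In any dimension, the small resonances of a volume-preserving Anosov diffeomorphism can be prescribed arbitrarily by a small perturbation near a fixed point. As a consequence, the Dyatlov–Zworski trace formula fails for a $C^\infty$ volume-preserving Anosov flow.

## 1. Introduction

Let $M$ be a closed connected $d$-manifold with a smooth positive probability measure $\mathrm{vol}$. Let $\mathcal A(M)$ be the set of $C^\infty$ volume-preserving Anosov diffeomorphisms, with the $C^\infty$ topology. Put $L_f\varphi=\varphi\circ f^{-1}$ and $\langle\varphi,\psi\rangle=\int\varphi\psi\,d\mathrm{vol}$. For $f\in\mathcal A(M)$, the series
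$$(I-zL_f)^{-1}=\sum_{n\ge0}z^nL_f^n:\ C^\infty(M)\to\mathcal D'(M)$$
extends meromorphically to $\mathbb C$, with polar parts of finite rank [GL, BT, FRS]. We call its poles the *poles of $f$*. Their inverses are the *Ruelle resonances*, which govern the asymptotics of correlations. Both are counted with multiplicity, defined as the rank of the residue of $(\lambda-L_f)^{-1}$. A pole or resonance is *cyclic* if the order of the pole equals its multiplicity, that is, if there is a single Jordan block.

The number $1$ is a simple resonance. The other resonances form a multiset $\operatorname{Res}_0(f)$, which is *admissible*: it lies in $\{0<|\lambda|<1\}$, is invariant under conjugation, and has finitely many elements outside each neighbourhood of $0$. It is empty exactly when $f$ is *superexponentially mixing*, meaning that correlations of smooth functions decay faster than every exponential. We ask which admissible multisets occur.

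### Previous results

Hyperbolic toral automorphisms have $\operatorname{Res}_0=\emptyset$. Adam [Ad] showed that generic analytic perturbations on $\mathbb T^2$ have a nontrivial resonance. Slipantschuk, Bandtlow and Just [SBJ1, SBJ2] and Pollicott and Sewell [PS] computed the spectra of maps built from Blaschke products. Each of those spectra is generated by finitely many numbers, and some of the nonlinear examples have $\operatorname{Res}_0=\emptyset$. Shchetka [Sh] found sharp double exponential mixing rates for such examples and showed that double exponential mixing is unstable. For analytic Anosov maps, Jézéquel [J3] proved that there are $O(|\log\rho|^d)$ resonances of modulus at least $\rho$, and that the exponent is attained on a dense set of maps of $\mathbb T^2$.

In the $C^\infty$ category, Jézéquel [J1] constructed weighted hyperbolic basic sets with arbitrarily fast growth of the number of resonances, or for which the trace formula fails. As he points out, these examples are not Anosov and do not have a natural weight. His recent work [J4] controls finitely many resonances at a time for generic expanding maps.

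### New results

**Theorem 1.** *Let $A\in\mathrm{GL}_2(\mathbb Z)$ be hyperbolic. A multiset $Z$ equals $\operatorname{Res}_0(g)$ for some $g\in\mathcal A(\mathbb T^2)$ homotopic to $A$ if and only if $Z$ is admissible.*

This follows from a local theorem valid in all dimensions. Let $p$ be a fixed point of $f$; on tori and nilmanifolds one always exists. Put $J=|\det Df_p|_{E^u}|$. Let $\theta_p<1$ be the larger of the spectral radii of $Df_p|_{E^s}$ and $Df_p^{-1}|_{E^u}$. Let $\Lambda_p$ be the larger of the spectral radii of $Df_p^{\pm1}$. For an integer $r\ge1$ set
$$\rho_r(p)=\big(J\,\theta_p^{1/2}\Lambda_p^{r/2}\big)^{-1}.$$
On a surface, $\rho_r(p)=\Lambda_p^{-(r+1)/2}$.

**Theorem 2.** *Let $f\in\mathcal A(M)$ fix $p$, and let $0<\rho<\rho_r(p)$ not be the modulus of a resonance of $f$. Let $Z$ be an admissible multiset in $\{|\lambda|<\rho\}$. Then there is $g\in\mathcal A(M)$ such that:*

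1. *$g$ is arbitrarily $C^r$-close to $f$, equals $f$ outside an arbitrarily small neighbourhood of $p$, and has the same Taylor series at $p$;*
2. *the resonances of $g$ in $\{|\lambda|\le\rho\}$ are exactly $Z$;*
3. *those in $\{|\lambda|>\rho\}$ are arbitrarily close to those of $f$, and the cyclic resonances of $f$ there are unchanged.*

Here two finite multisets are close if some bijection between them moves each point only slightly.

Dyatlov and Zworski [DZ1] proposed the trace formula
$$\sum_{\mu\in\operatorname{Res}(P)}e^{-i\mu t}=\sum_\gamma\frac{T_\gamma^\#\,\delta(t-T_\gamma)}{|\det(I-\mathcal P_\gamma)|},\qquad t>0,\tag{1}$$
for $C^\infty$ Anosov flows; it is stated as a conjecture in [J1]. The left sum is over the resonances of the flow. The right sum is over closed orbits, with period $T_\gamma$, primitive period $T^\#_\gamma$ and linearized Poincaré map $\mathcal P_\gamma$. The formula holds in ultradifferentiable classes containing the Gevrey classes [J2], and a local version always holds [JZ].

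**Corollary 3.** *There are $g\in\mathcal A(\mathbb T^2)$, arbitrarily $C^\infty$-close to the cat map, such that (1) is false for the suspension flow of $g$ with roof function $1$.*

**Corollary 4.** *Among the maps in $\mathcal A(M)$ that have a fixed point, those with finitely many resonances are dense. On the other hand, for any function $\mathcal N:(0,1)\to(0,\infty)$, a generic such map satisfies*
$$\limsup_{\rho\to0}\ \#\{\lambda\in\operatorname{Res}_0(g):|\lambda|>\rho\}/\mathcal N(\rho)=\infty .$$

**Corollary 5.** *(a) For every $r$, every volume-preserving map sufficiently $C^\infty$-close to a hyperbolic toral automorphism is a $C^r$-limit of superexponentially mixing maps in $\mathcal A(\mathbb T^d)$.*

*(b) Let $a_n>0$ with $a_n^{1/n}\to0$. There are a superexponentially mixing $g\in\mathcal A(\mathbb T^2)$ and real-analytic functions $\varphi,\psi$ of mean zero with $\sup_n|\langle L_g^n\varphi,\psi\rangle|/a_n=\infty$.*

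In particular, for $C^\infty$ maps superexponential mixing does not imply double exponential mixing on analytic observables. So the converse of [Sh, Lemma E.1] is false.

Theorem 1 cannot hold for analytic maps, by [J3]. The flows in Corollary 3 are not mixing, and we make no claim about (1) for contact flows.

### Method

We perturb $f$ on the orbits that spend exactly $n$ steps near $p$, with an amplitude $c_n$. Up to invertible factors and a small error, this subtracts from $I-zL_f$ a rank-one operator multiplied by $C(z)=\sum c_nz^n$. The error stays small on a disc that is larger, by a definite factor, than the disc on which $C$ is bounded. We choose $C$ to place the poles in the annulus between the two discs, and iterate.

Encoding Taylor coefficients in long visits to a fixed point is done, with weights, in [J1]. The choice of $C$ is modelled on pole placement by feedback in control theory [YBL]. The function spaces adapt ideas from [FR, FRS, BT].

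## 2. Function spaces

We use two standard facts.

**(F1)** [KH, LMM] Each $f\in\mathcal A(M)$ is mixing, and all its stable leaves are dense. Local stable leaves are smooth and vary continuously in the $C^\infty$ topology. In a foliation box, $\mathrm{vol}$ disintegrates into smooth densities on the leaves, which also vary continuously in $C^\infty$. Consequently, if $O$ is an open piece of a stable leaf, every local stable disc is a $C^\infty$-limit of discs contained in $f^{-m}O$, with $m\to\infty$. The symmetric statements hold for unstable leaves.

**(F2)** (Gohberg–Sigal; see [DZ2, Appendix C].) Let $\mathcal M(z)$ be a holomorphic family of Fredholm operators on a disc, invertible at some point. Its multiplicity $\frac1{2\pi i}\operatorname{tr}\oint_{z_0}\mathcal M^{-1}\mathcal M'\,dz$ at $z_0$ is unchanged by multiplication by invertible holomorphic families. For $I-zL$ it is the algebraic multiplicity of the eigenvalue $1/z_0$. For a finite-rank perturbation of $I$ it is the order of vanishing of the determinant.

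Fix $f\in\mathcal A(M)$ and write $L=L_f$. Let $E^+,E^-\subset T^*M$ be the annihilators of $E^u,E^s$. The lift $\hat f=(Df^{-1})^{\mathsf t}$ expands $E^+$ and contracts $E^-$. In an adapted metric, the continuous quadratic form $Q(\xi)=|\xi_+|^2-|\xi_-|^2$ satisfies $Q(\hat f\xi)-Q(\xi)\ge c|\xi|^2$.

Take finitely many volume-preserving charts $\kappa_i$ and real smooth functions $\chi_i$ supported in them, with $\sum\chi_i^2=1$. Let $Q_i$ be the constant form on $\mathbb R^d$ obtained by freezing $Q$ at a point of $\operatorname{supp}\chi_i$. If the supports are small, then
$$\pm Q_i(\xi)\ge c|\xi|^2\quad\text{for }\xi\in E^\pm_x,\ x\text{ near }\operatorname{supp}\chi_i.\tag{2}$$
Moreover, for all $g$ in a $C^1$-neighbourhood $\mathcal W$ of $f$ in $\mathcal A(M)$,
$$Q_i(\hat g\xi)-Q_j(\xi)\ge c|\xi|^2\quad\text{for }\xi\in T_x^*M,\ x\in\operatorname{supp}\chi_j\cap g^{-1}\operatorname{supp}\chi_i.\tag{3}$$

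Let $\Gamma$ be the set of pairs $\gamma=(i,\xi)$ with $\xi\in\mathbb R^d$. Put
$$e_\gamma=\chi_ie^{2\pi\sqrt{-1}\,\xi\cdot\kappa_i},\qquad T\varphi(\gamma)=\langle\varphi,\bar e_\gamma\rangle,\qquad \ell(\gamma)=\lfloor b\operatorname{arsinh}Q_i(\xi)\rfloor,$$
where $b\ge1$ is fixed in the proof of Lemma 6. The map $T:L^2(M)\to L^2(\Gamma)$ is an isometry, and $e^{|\ell|}$ grows polynomially. For $s>0$, let $H_s\subset\mathcal D'(M)$ be the completion of $C^\infty(M)$ in the norm $\|e^{-s\ell}T\varphi\|_{L^2}$. By (2),
$$U\in H_s\text{ for all large }s\ \Longrightarrow\ \operatorname{WF}(U)\cap E^-=\emptyset.\tag{4}$$

For $\gamma=(i,\xi)$ and $\gamma'=(j,\xi')$, write
$$\mu=|\xi|+|\xi'|,\qquad \Delta\ell=\ell(\gamma)-\ell(\gamma').$$
The *kernel* of an operator $K$ is $k(\gamma,\gamma')=\langle Ke_{\gamma'},\bar e_\gamma\rangle$. The norm of $K$ on $H_s$ is at most the *weighted norm* of $k$, by which we mean the operator norm of $e^{-s\Delta\ell}k$ on $L^2(\Gamma)$.

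The level sets of $\ell$ decompose $L^2(\Gamma)$ orthogonally. Hence $k\mathbf 1_{\Delta\ell=m}$ has norm at most $\|K\|_{L^2\to L^2}$ on $L^2(\Gamma)$. Therefore
$$k\mathbf 1_{\Delta\ell\ge m_0}\ \text{ has weighted norm at most }\ \|K\|_{L^2\to L^2}\sum_{m\ge m_0}e^{-sm}.\tag{5}$$

**Lemma 6.** *(a) For $g\in\mathcal W$, the operator $L_g$ on $H_s$ is the sum of a compact operator and an operator of norm at most $(e^s-1)^{-1}$.*

*(b) If $g_k\to f$ in $\mathcal A(M)$ and $f$ has no pole of modulus $R$, then the poles of $g_k$ in $|z|\le R$ converge to those of $f$, with multiplicities.*

*Proof.* (a) The kernel of $L_g$ is an oscillatory integral with phase $\xi'\cdot\kappa_j-\xi\cdot\kappa_i\circ g$. Suppose that $\mu\ge1$ and that, somewhere on the support, the gradient of the phase is at most a small constant times $\mu$. Then (3) gives $Q_i(\xi)-Q_j(\xi')\ge c'\mu^2$. Both values are $O(\mu^2)$, so their inverse hyperbolic sines differ by at least some $c''>0$. Taking $b\ge1/c''$ gives $\Delta\ell\ge1$.

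By non-stationary phase, the kernel therefore decreases rapidly in $\mu$ on $\{\Delta\ell\le0\}$. This part is Hilbert–Schmidt after weighting. Apply (5) to the rest, and compress both parts to the closed subspace $H_s$.

(b) The compact parts converge in norm, by dominated convergence. So for large $s$ there is a finite-rank $F$ such that $L-F$ and $L_{g_k}-F$ have norm at most $1/(2R)$ for large $k$. Also $L_{g_k}\to L$ strongly, since the convergence holds on $C^\infty(M)$. Thus the finite determinants
$$\det\big(I-z(I-z(L_{g_k}-F))^{-1}F\big)$$
converge uniformly on $|z|\le R$. Apply (F2) and Rouché's theorem. ∎

In (b) we used the following observation, which will be used again. If $I-zL_g$ is Fredholm on $H_s$ throughout a disc centred at $0$, then the poles of its inverse there are the poles of $g$, with the same orders and multiplicities. This holds because $C^\infty(M)$ is dense in $H_s\subset\mathcal D'(M)$.

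An *unstable density* is a smooth compactly supported density on a disc in an unstable leaf, regarded as a measure on $M$. *Stable densities* are defined in the same way.

**Lemma 7.** *For $s\ge d$, unstable densities $u$ belong to $H_s$ and stable densities $v$ belong to $H_s^*$. They depend continuously on the disc and the density in the $C^\infty$ topology. If $U\in H_s$ vanishes near $\operatorname{supp}v$, then $\langle v,U\rangle=0$.*

*Proof.* The function $Tu$ is bounded. By non-stationary phase it decreases rapidly, except where $\xi$ makes a small angle with some $E_x^+$, $x\in\operatorname{supp}\chi_i$. There, (2) gives $e^{-s\ell}\le C(1+|\xi|)^{-2s}$. So $e^{-s\ell}Tu\in L^2$. Likewise $e^{s\ell(\gamma)}\langle v,e_\gamma\rangle\in L^2$, and $\langle v,\varphi\rangle=\int T\varphi(\gamma)\langle v,e_\gamma\rangle\,d\gamma$.

These bounds are locally uniform in the disc and the density, and they persist under small translations in a chart. Dominated convergence gives the continuity. It also shows that mollifications of $u$ and $v$ converge in $H_s$ and $H_s^*$, which proves the remaining claims. ∎

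## 3. The dynamics near the fixed point

Fix $\theta_p<\theta_0<\theta<1$ and $\Lambda>\Lambda_p$. Take coordinates $(x,y)$ at $p$ in which the local unstable and stable manifolds are $\{y=0\}$ and $\{x=0\}$. Then
$$f(x,y)=(A_ux+\alpha(x,y),\,A_sy+\beta(x,y)),\qquad \alpha(0,y)=0,\quad\beta(x,0)=0,$$
and $D\alpha,D\beta$ vanish at $0$. Choose norms with $\|A_u^{-1}\|,\|A_s\|<\theta_0$ and $\|A_u\|,\|A_s^{-1}\|<\Lambda$.

We work in a box $\{|x|,|y|\le a\}$ on which $D\alpha$ and $D\beta$ are small. There $f$ expands $|x|$ by at least $\theta_0^{-1}$, multiplies $|y|$ by at most $\theta_0$, and satisfies $\sup\|Df^{\pm1}\|<\Lambda$. Choose open balls $O^u$ and $O^s$ with closures in $\{\theta_0a<|x|<a\}$ and $\{\theta_0a<|y|<a\}$. We also regard them as discs in the local unstable and stable manifolds. The discs $f^{-j}O^u$, $j\ge0$, are pairwise disjoint.

A *passage* of length $n$ is an orbit segment $(x_j,y_j)_{0\le j\le n}$ in the box with $y_0\in O^s$ and $x_n\in O^u$. Only its last point has $|x|>\theta_0a$, and only its first point has $|y|>\theta_0a$. Hence two passages with a common point coincide. Put $n_-=\lfloor n/2\rfloor$ and $n_+=n-n_-$.

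The next lemma is a version of Shilnikov's boundary value problem.

**Lemma 8.** *For $(x,y)\in O^u\times O^s$ there is a unique passage of length $n$ with $x_n=x$ and $y_0=y$. Let $\Psi_n(x,y)$, $\Theta_n(x,y)$, $\Phi_n(x,y)$ be its points at times $0$, $n_-$, $n$. For each $k$, uniformly in $n$:*

*(a) $\|\Phi_n-(x,0)\|_{C^k}+\|\Psi_n-(0,y)\|_{C^k}\le C_k\theta^n$;*

*(b) $\Theta_n$ is a diffeomorphism onto an open set $\Omega_n$, with $\|\Theta_n\|_{C^k}\le C_k\theta^{n/2}$ and $\|\Theta_n^{-1}\|_{C^k}\le C_k\Lambda^{kn/2}$;*

*(c) $\Theta_n^*\mathrm{vol}=J^{-n}\sigma_n\,dx\,dy$, with $\|\log\sigma_n\|_{C^k}\le C_k$.*

*Proof.* The equations
$$x_n=x,\quad y_0=y,\quad x_j=A_u^{-1}(x_{j+1}-\alpha(x_j,y_j)),\quad y_{j+1}=A_sy_j+\beta(x_j,y_j)$$
form a fixed point problem for a contraction in the supremum norm. Its derivatives of each order are bounded independently of $n$. So the solution is unique, and it is bounded in each $C^k$ as a function of $(x,y)$, uniformly in $j$ and $n$.

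Also $|x_j|\le a\theta_0^{n-j}$ and $|y_j|\le a\theta_0^j$. The interpolation inequality $\|w\|_{C^k}\le C\|w\|_{C^0}^{1-k/m}\|w\|_{C^m}^{k/m}$, with $m$ large, gives
$$\|x_j\|_{C^k}\le C_k\theta^{n-j},\qquad\|y_j\|_{C^k}\le C_k\theta^j.$$
This proves (a) and the first bound in (b). The inverse of $\Theta_n$ consists of the $x$-component of $f^{n_+}$ and the $y$-component of $f^{-n_-}$, so the chain rule gives the second bound.

For (c), write $Df^j\{dy=0\}$ along the passage as the graph of a matrix $S_j$. Then $S_0=0$ and
$$S_{j+1}=(\beta_x+(A_s+\beta_y)S_j)A_j^{-1},\qquad A_j=A_u+\alpha_x+\alpha_yS_j,$$
with derivatives taken at $(x_j,y_j)$. This recursion is a uniform contraction on $\{\|S\|\le1\}$, so the $S_j$ are uniformly bounded in each $C^k$. Since $D\alpha(0)=0$,
$$\big\|\log|\det A_j|-\log J\big\|_{C^k}\le C_k\theta^{\min(j,n-j)}.$$
Now sum over $j$, and use $|\det D\Psi_n|=\prod_{j<n}|\det A_j|^{-1}$ and $\Theta_n^*\mathrm{vol}=\Psi_n^*\mathrm{vol}$. ∎

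Since distinct passages are disjoint, the sets $\Omega_n$ are pairwise disjoint, and
$$f^j\Omega_n\cap\Omega_m=\emptyset\qquad\text{for }1\le j\le n_++m_-.\tag{6}$$

Let $\mathcal U$ and $\mathcal V$ be the spaces of real smooth compactly supported densities of integral zero on $O^u$ and on $O^s$.

**Lemma 9.** *Let $|z|>1$, $s\ge d$ and $e^s-1>|z|$.*

*(a) If $U\in H_s$ satisfies $U=zLU$ and is annihilated by $\mathcal V$, then $U=0$.*

*(b) If $V\in H_s^*$ satisfies $V=zV\circ L$ and annihilates $\mathcal U$, then $V=0$.*

*(c) If $z$ is not a pole and $0\ne u\in\mathcal U$, then $\langle v,(I-zL)^{-1}u\rangle\ne0$ for some $v\in\mathcal V$.*

*Proof.* Suppose that $(I-zL)U=u\in\mathcal U$ and that $\mathcal V$ annihilates $U$. Let $\Sigma$ be the closure of $\bigcup_{j\ge1}f^{-j}\operatorname{supp}u$. We claim that $\operatorname{supp}U\subset\Sigma$.

There is a constant $c$ such that $\langle v,U\rangle=c\int v$ for all stable densities $v$ on $O^s$. Let $v'$ be a stable density supported in $f^{-m}O^s\setminus\Sigma$. Pair $f^m_*v'$ with the identity $U=\sum_{j<m}z^jL^ju+z^mL^mU$. The terms containing $u$ vanish, because the supports are disjoint. Hence
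$$\langle v',U\rangle=cz^{-m}\textstyle\int v'.$$
Let $m\to\infty$. By (F1) and Lemma 7, $U$ is annihilated by every stable density supported outside $\Sigma$. By disintegration, every test function supported outside $\Sigma$ is an integral, in $H_s^*$, of such densities. This proves the claim.

Taking $u=0$ gives (a). The same argument with unstable densities on $f^mO^u$ shows that $V$ annihilates $C^\infty(M)$, which gives (b).

Suppose that (c) fails, and let $U=(I-zL)^{-1}u$. As distributions,
$$U=z^{-m}L^{-m}U-\sum_{j=1}^mz^{-j}L^{-j}u.$$
The first term is supported in $f^{-m}\Sigma$, which shrinks to $p$. So $U=-\sum_{j\ge1}z^{-j}L^{-j}u$ away from $p$.

By analytic continuation from small $z$, the distribution $U$ does not depend on $s$, so (4) applies. At $p$ the space $E^-$ consists of the covectors $(\xi,0)$. Thus, for a cutoff $\chi$ equal to $1$ near $p$ and with small support, the pushforward of $\chi U$ under $(x,y)\mapsto x$ is a smooth function $w$.

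For large $j$, we have $w\,dx=-z^{-j}L^{-j}u$ on $f^{-j}O^u$. This disc has diameter $O(\theta^j)$, and $w$ vanishes on an open part of it. By Taylor's formula, $|w|\le C_k\theta^{kj}$ on the disc for every $k$. But the integral of $|w|$ over the disc is $|z|^{-j}\int|u|$. This is a contradiction. ∎

## 4. Perturbations that are almost of rank one

Let $r\ge1$ and $R>J\theta^{1/2}\Lambda^{r/2}$. Since $\theta\Lambda>1$, we have $R>J>1$. Define $\tau<1$ and $\varepsilon_0>0$ by
$$\tau^2=\max(\theta,J/R),\qquad e^{(d+2)\varepsilon_0}=1/\tau.$$
Fix $u\in\mathcal U$, a finite-dimensional normed subspace $\mathcal V_0\subset\mathcal V$, and a constant $C_0$. Consider a finite sequence $(v_n)_{n\ge n_0}$ in $\mathcal V_0$ with
$$|v_n|\le C_0R^{-n}.\tag{7}$$
In this section $n_0$ is large, and constants do not depend on $n$, on $n_0$ or on the sequence.

Identify densities with functions using $dx$ and $dy$. Write $u=\operatorname{div}\mathbf u$ and $v_n=\operatorname{div}\mathbf v_n$, where the vector fields have compact support in $O^u$ and $O^s$, and $\mathbf v_n$ depends linearly on $v_n$. The vector field
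$$\Xi_n(x,y)=\big(-\mathbf u(x)v_n(y),\ u(x)\mathbf v_n(y)\big)$$
has divergence zero. Let $\eta_n^t$ be the flow of $J^n\sigma_n^{-1}\Xi_n$. It preserves $\sigma_n\,dx\,dy$, and
$$\|\eta_n^t-\mathrm{id}\|_{C^k}\le C_k(J/R)^n\qquad\text{for }|t|\le1.$$

Put $h_n=\Theta_n\eta_n^1\Theta_n^{-1}$ on $\Omega_n$, extended by the identity, and define
$$g=f\circ\prod_nh_n.$$
This is a smooth volume-preserving diffeomorphism. Since $h_n-\mathrm{id}=(\Theta_n\circ\eta_n^1-\Theta_n)\circ\Theta_n^{-1}$, Lemma 8(b) gives
$$\|h_n-\mathrm{id}\|_{C^r}\le C\big(J\theta^{1/2}\Lambda^{r/2}/R\big)^n.\tag{8}$$
The supports of the $h_n$ are disjoint, avoid $p$, and shrink to $p$. Hence $g\to f$ in $C^r$ as $n_0\to\infty$. In particular, $g$ and all the maps $f\circ h_n$ lie in $\mathcal W$.

Put $V_n=L_{h_n}-I$ and $K_n=L^{n_+}V_nL^{n_-}$. The operator $LV_n=L_{f\circ h_n}-L$ is bounded on $H_s$, and therefore so is $K_n$.

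**Lemma 10.** *There are polynomials $Y_\pm(z)$, with coefficients bounded on $H_s$, such that $Y_\pm^2=0$ and*
$$(I+Y_-)(I-zL_g)(I+Y_+)=I-zL-\sum_nz^nK_n.$$

*Proof.* We have $L_g=L+\sum LV_n$. By (6), $V_mL^jV_n=0$ for $1\le j\le n_++m_-$. Set
$$Y_+=\sum_n\sum_{j=1}^{n_+-1}(zL)^jV_n,\qquad Y_-=\sum_n\sum_{j=0}^{n_--1}(zL)^{n_+}V_n(zL)^j.$$
Then $V_mY_+=0$ and $Y_-L^{n_+}V_n=0$, so $Y_\pm^2=0$. Telescoping gives
$$(I-zL_g)(I+Y_+)=I-zL-\sum_n(zL)^{n_+}V_n.$$
Multiply on the left by $I+Y_-$ and telescope again. ∎

Write $u\otimes v$ for the operator $\varphi\mapsto\langle v,\varphi\rangle u$.

**Lemma 11.** *For $s\ge d$,*
$$\|K_n-u\otimes v_n\|_{H_s\to H_s}\le C_s\big((\tau/R)^n+e^{-(s-d)\varepsilon_0n/4}\big).$$

*Proof.* Change variables by $\Theta_n$, differentiate along the flow, and use the invariance of $\sigma_n\,dx\,dy$. This gives
$$\begin{aligned}\langle K_n\varphi,\psi\rangle&=J^{-n}\int\varphi(\Psi_n)\,\big[\psi(\Phi_n\circ\eta_n^1)-\psi(\Phi_n)\big]\,\sigma_n\,dx\,dy\\&=\int_0^1\!\!\int\varphi(\Psi_n\circ\eta_n^{-t})\ \Xi_n(\psi\circ\Phi_n)\,dx\,dy\,dt.\end{aligned}\tag{9}$$
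If we replace $\Psi_n\circ\eta_n^{-t}$ by $(0,y)$ and $\Phi_n$ by $(x,0)$, integration by parts gives exactly $\langle v_n,\varphi\rangle\langle u,\psi\rangle$.

Join these two pairs of maps by a line segment. Every pair $(\Psi,\Phi)$ on the segment is $O(\tau^{2n})$-close to $((0,y),(x,0))$ in each $C^k$. Let $k_n$ and $k_n^0$ be the kernels of $K_n$ and $u\otimes v_n$. By (9), they are averages of oscillatory integrals with phases
$$\phi=\xi'\cdot\kappa_j(\Psi)-\xi\cdot\kappa_i(\Phi)$$
and amplitudes that are $O(R^{-n}(1+\mu))$ in each $C^k$. Differentiating along the segment shows that $k_n-k_n^0$ has the same form, with amplitudes
$$O\big(R^{-n}\tau^{2n}(1+\mu)^2\big).\tag{10}$$

Suppose that $|\nabla\phi|+\tau^{2n}\mu\le\nu$ at a point of the support of an amplitude. The $x$-derivative shows that $\xi$ is within $C\nu$ of $E^+_{(x,0)}$. The $y$-derivative shows that $\xi'$ is within $C\nu$ of $E^-_{(0,y)}$. By (2),
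$$Q_i(\xi)\ge c|\xi|^2-C\nu^2,\qquad Q_j(\xi')\le-c|\xi'|^2+C\nu^2.\tag{11}$$
We estimate the weighted norm of $k_n-k_n^0$ on four regions.

*Region 1: $\Delta\ell<0$.* Here $Q_i(\xi)<Q_j(\xi')$, so (11) forces $|\nabla\phi|\ge c'\mu$. Non-stationary phase and (10) give $|k_n-k_n^0|\le C_mR^{-n}\tau^{2n}(1+\mu)^{-m}$ for all $m$. The weights grow polynomially, so the weighted norm is $O(R^{-n}\tau^{2n})$.

*Region 2: $0\le\Delta\ell<\varepsilon_0n/4$ and $\mu\le e^{\varepsilon_0n}$.* The weight is at most $1$, and the region has measure $O(e^{2d\varepsilon_0n})$. By (10), the Hilbert–Schmidt norm is
$$O\big(R^{-n}\tau^{2n}e^{(d+2)\varepsilon_0n}\big)=O\big((\tau/R)^n\big).$$

*Region 3: $0\le\Delta\ell<\varepsilon_0n/4$ and $\mu>e^{\varepsilon_0n}$.* We claim that $|\nabla\phi|\ge\mu e^{-\varepsilon_0n/4}$. Otherwise (11) holds with $\nu=2\mu e^{-\varepsilon_0n/4}\ge1$. One of $|\xi|,|\xi'|$ is at least $\mu/2$, and in either case
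$$\operatorname{arsinh}Q_i(\xi)-\operatorname{arsinh}Q_j(\xi')\ge\operatorname{arsinh}(c'\mu^2)-\operatorname{arsinh}(C\nu^2)\ge\varepsilon_0n/2-C'.$$
For large $n$ this contradicts $\Delta\ell<\varepsilon_0n/4$.

Thus $|\nabla\phi|\ge\mu^{3/4}$, while all derivatives of $\phi$ are $O(\mu)$. Each integration by parts gains a factor $\mu^{-1/2}$ [Hö, Theorem 7.7.1]. So both kernels are $O(\mu^{-m})$ for all $m$, and the weighted norm is $O(e^{-mn})$ for all $m$.

*Region 4: $\Delta\ell\ge\varepsilon_0n/4$.* Since $\|K_n\|_{L^2\to L^2}\le2$, estimate (5) bounds the weighted norm of $k_n$ by $Ce^{-s\varepsilon_0n/4}$. By the proof of Lemma 7, $e^{-d\Delta\ell}k_n^0$ has bounded Hilbert–Schmidt norm. So the weighted norm of $k_n^0$ is $O(e^{-(s-d)\varepsilon_0n/4})$. ∎

## 5. Moving zeros

A holomorphic function is *real* if it commutes with complex conjugation.

Let $0<R<R'<R''$. Let $D,N$ be real and holomorphic near $\{|z|\le R''\}$, with $D(0)=1$. Assume that neither has a zero on $|z|=R$ or in $R'<|z|\le R''$. Call a point of the disc *inner* if $|z|<R$ and *outer* if $|z|>R$. Assume that
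$$\operatorname{ord}_\zeta N<\operatorname{ord}_\zeta D\quad\text{at every outer zero }\zeta\text{ of }N.\tag{12}$$
Let $P,P_*$ be real polynomials that equal $1$ at $0$ and have no zero in common with $N$. Assume that $P$ divides $D$ and has only inner zeros, and that the zeros of $P_*$ lie in $R<|z|\le R'$. Let $\mathcal Z$ be the multiset consisting of the inner zeros of $D$, the zeros of $P_*$, and the outer zeros of $N$.

Let $\mathcal X(\delta,n_0)$ be the set of pairs $(\tilde D,\tilde N)$ of real holomorphic functions on $|z|<R''$ that are uniformly $\delta$-close to $(D,N)$ and satisfy $\tilde D-D=O(z^{n_0})$ at $0$. We give it the supremum metric.

**Lemma 12.** *Let $\varepsilon>0$, and let $\delta>0$ be sufficiently small. For every $n_0\ge1$ there are $n_1$ and a continuous map assigning to each $(\tilde D,\tilde N)\in\mathcal X(\delta,n_0)$ a real polynomial $C=\sum_{n=n_0}^{n_1}c_nz^n$ such that:*

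*(a) $|C|\le1$ on $|z|\le R$;*

*(b) $PP_*$ divides $\tilde D+C\tilde N$;*

*(c) the zeros of $\tilde D+C\tilde N$ in $|z|\le(R'+R'')/2$ form a multiset $\varepsilon$-close to $\mathcal Z$.*

*Proof.* We use Hermite interpolation. Let $q$ be a polynomial, and let $h$ be holomorphic near a finite union of disjoint closed discs whose interiors contain the zeros of $q$. The polynomial
$$I_qh(z)=\frac1{2\pi i}\oint\frac{h(w)}{q(w)}\,\frac{q(w)-q(z)}{w-z}\,dw$$
has degree less than $\deg q$ and depends continuously on $q$ and $h$. Inside the discs,
$$h(z)-I_qh(z)=\frac{q(z)}{2\pi i}\oint\frac{h(w)\,dw}{q(w)(w-z)}.\tag{13}$$
Conjugation-symmetric data give a real polynomial.

Surround the zeros $\zeta$ of $DNP_*$ by disjoint closed discs $\Delta_\zeta$ of a common radius less than $\varepsilon$, avoiding the circles of radii $R$ and $(R'+R'')/2$. By (12), we may assume $|D|<|N|$ on $\Delta_\zeta\setminus\{\zeta\}$ for each outer zero $\zeta$ of $N$. Choose $R^+\in(R,R')$ so that all outer discs lie in $|z|>R^+$. All estimates below are uniform on $\mathcal X(\delta,n_0)$.

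*Step 1: restore the zeros of $P$.* Put
$$C_1=z^{n_0}I_P\Big[\frac{D-\tilde D}{z^{n_0}\tilde N}\Big],\qquad D_1=\tilde D+C_1\tilde N.$$
By the maximum principle, $|(D-\tilde D)/z^{n_0}|\le\delta(R'')^{-n_0}$. Hence $C_1=O(\delta)$ on $|z|\le R''$, with a constant independent of $n_0$. So $D_1=D+O(\delta)$, and $P$ divides $D_1$.

*Step 2: replace the outer zeros.* For each outer zero $\zeta$ of $N$ choose a sign $\epsilon_\zeta$, equal to $+1$ if $\zeta$ is not real. By Rouché's theorem, $D_1+\epsilon_\zeta\tilde N$ has exactly $\operatorname{ord}_\zeta N$ zeros in $\Delta_\zeta$. Let $B$ be the polynomial whose zeros are all these zeros together with those of $P_*$. Let $A$ be the polynomial whose zeros are the outer zeros of $D_1$. Normalize by $A(0)=B(0)=1$. Both polynomials are real and depend continuously on $(D_1,\tilde N)$.

The function
$$W_\zeta=\frac{(D_1+\epsilon_\zeta\tilde N)A}{D_1B}$$
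is holomorphic and has no zeros on $\Delta_\zeta$. When $(D_1,\tilde N)=(D,N)$, the polynomials $A,B$ do not depend on the signs, and $W_\zeta(\zeta)=\epsilon_\zeta\cdot(NA/DB)(\zeta)$. For real $\zeta$, choose the sign to make this number positive. For small $\delta$, the $W_\zeta$ then have uniformly bounded logarithms $\omega_\zeta$, which are conjugation-symmetric and continuous in the data. Also put $\omega_0=\log(A/B)$ on $|z|\le R^+$, with $\omega_0(0)=0$.

Let $N_{\rm in}$ and $N_{\rm out}$ be the monic polynomials formed from the inner and outer zeros of $\tilde N$. For $m'\ge m\ge n_0$ define
$$H_0=I_{z^mN_{\rm in}}\omega_0,\qquad H=H_0+z^{m'}N_{\rm in}\,I_{N_{\rm out}}\Big[\frac{\omega_\zeta-H_0}{z^{m'}N_{\rm in}}\Big],$$
where the bracket is defined disc by disc. Then
$$H\equiv\omega_0\pmod{z^{n_0}N_{\rm in}}\ \text{ on }|z|\le R,\qquad H\equiv\omega_\zeta\pmod{N_{\rm out}}\ \text{ on }\Delta_\zeta.$$
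On $|z|\le R$, formula (13) gives $H_0-\omega_0=O((R/R^+)^m)$. For fixed $m$, we also have $H-H_0=O((R/R^+)^{m'})$ there. Choosing first $m$ and then $m'$ large, we make $H-\omega_0$ as small as we wish on $|z|\le R$.

Let $G=D_1Be^H/A$. This function is holomorphic on $|z|<R''$ and divisible by $PP_*$. Its zeros lie in the chosen discs, with the same count in each disc as $\mathcal Z$. Outside the open discs, $|G|$ is uniformly bounded below. Moreover,
$$G=D_1e^{H-\omega_0}\ \text{ on }|z|\le R,\qquad G=(D_1+\epsilon_\zeta\tilde N)e^{H-\omega_\zeta}\ \text{ on }\Delta_\zeta.$$
Therefore $C_2=(G-D_1)/\tilde N$ is holomorphic and uniformly bounded on $|z|<R''$. It is $O(z^{n_0})$ at $0$ and is as small as we wish on $|z|\le R$. We have $G=\tilde D+(C_1+C_2)\tilde N$.

*Step 3: pass to a polynomial.* Put $C=I_{z^{m''}PP_*}(C_1+C_2)$ with $m''\ge n_0$. Then $C=O(z^{n_0})$ and (b) holds. By (13), $C\to C_1+C_2$ uniformly on $|z|\le(R'+R'')/2$ as $m''\to\infty$. For large $m''$ this gives (a) and, by Rouché's theorem, (c). The integers $m,m',m''$ can be chosen independently of $(\tilde D,\tilde N)$, so the construction is continuous and $\deg C$ is bounded. ∎

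## 6. Proof of Theorem 2

**Proposition 13.** *Let $f\in\mathcal A(M)$ fix $p$. Suppose that $R>1/\rho_r(p)$, that $f$ has no pole of modulus $R$, and that*
$$R<R'<R\cdot\max(\theta_p,J/R)^{-1/2}.$$
*Let $Z_*$ be a finite conjugation-invariant multiset in $R<|z|\le R'$. Then there is $g\in\mathcal A(M)$, arbitrarily $C^r$-close to $f$, and equal to $f$ both near $p$ and outside an arbitrarily small neighbourhood of $p$, such that:*

*(i) the poles of $g$ in $R\le|z|\le R'$ are exactly $Z_*$, and they are cyclic;*

*(ii) the poles of $g$ in $|z|<R$ are arbitrarily close to those of $f$, and each cyclic pole of $f$ there is a cyclic pole of $g$ of the same multiplicity.*

*Proof.* It suffices to obtain (ii) together with the following.

- If $f$ has poles in $R\le|z|\le R'$, then $g$ has strictly fewer there, and none of modulus $R$.
- If $f$ has no poles there, then (i) holds.

Indeed $Dg_p=Df_p$, so we can repeat the first step finitely many times with the same $R,R'$ and then take the second.

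Choose $\theta,\Lambda$ close to $\theta_p,\Lambda_p$, so that Section 4 applies and $R'<R/\tau$. Choose $R''\in(R',R/\tau)$ so that $f$ has no pole in $R'<|z|\le R''$. Take $s$ so large that
$$e^s-1>4R'',\qquad R''e^{-(s-d)\varepsilon_0/4}<1.$$
By Lemma 6, $L=S+F$ on $H_s$, with $F$ of finite rank and $\|S\|\le1/(4R'')$. Conjugation is an isometry of $H_s$, so we may take $S$ and $F$ real. By (F2), the zeros of
$$D(z)=\det\big(I-z(I-zS)^{-1}F\big)$$
in $|z|\le R''$ are the poles of $f$.

*Choice of $u$.* At a pole $z_0$ with $1<|z_0|\le R''$, let $\Pi\neq0$ be the leading Laurent coefficient of $(I-zL)^{-1}$. Then $\Pi=z_0L\Pi=z_0\Pi L$. By Lemma 9(b), $\Pi$ does not vanish on $\mathcal U$. Choose $0\ne u\in\mathcal U$ outside the kernels of these finitely many operators. By Lemma 9(a), for each such $z_0$ there is $v\in\mathcal V$ with $\langle v,\Pi u\rangle\neq0$.

*Choice of $v(z)$.* A determinant is affine in a rank-one perturbation. Thus, for $v\in\mathcal V$ and $w\in\mathbb C$,
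$$\det\big(I-(I-zS)^{-1}(zF+w\,u\otimes v)\big)=D(z)+wN_v(z),$$
where $N_v=-D\,\langle v,(I-zL)^{-1}u\rangle$ is holomorphic.

In the ring of functions holomorphic near $|z|\le R''$, the $N_v$ generate a principal ideal. Its generator can be taken to be a real polynomial $N_0=\sum_j\alpha_jN_{v^j}$, where the sum is finite and the $\alpha_j$ are real. Replace the $\alpha_j$ by Taylor polynomials of high degree. This multiplies $N_0$ by a function close to $1$. Call the result $N$, and put $v(z)=\sum_j\alpha_j(z)v^j$.

At each point of the disc, $\operatorname{ord}N=\min_v\operatorname{ord}N_v$. By Lemma 9(c) and the choice of $u$, every zero of $N$ in $1<|z|\le R''$ is a zero of $D$ of strictly higher order. Also $N\ne0$ at every cyclic pole other than $1$.

Let the zeros of $P$ be the cyclic poles of $f$ in $1<|z|<R$, with multiplicity. In the first case above, put $P_*=1$. In the second case $N$ has no outer zeros, and we let the zeros of $P_*$ be $Z_*$. The hypotheses of Lemma 12 hold. Fix a small $\varepsilon$ and a corresponding $\delta$.

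*The fixed point argument.* Take $n_0$ large and let $n_1$ be given by Lemma 12. Let $\mathcal C$ be the compact convex set of real polynomials $C=\sum_{n_0}^{n_1}c_nz^n$ with $|C|\le1$ on $|z|\le R$. For $C\in\mathcal C$ write
$$C(z)v(z)=\sum_{n\ge n_0}z^nv_n.$$
Cauchy's estimates give (7), with $C_0$ independent of $n_0$ and $n_1$. Let $g$ be the map constructed from $(v_n)$ in Section 4, and put
$$E_C(z)=\sum_nz^n(K_n-u\otimes v_n).$$
By Lemma 11 and the choice of $R''$ and $s$, we have $\sup_{|z|\le R''}\|E_C(z)\|\to0$ as $n_0\to\infty$, uniformly in $n_1$ and $C$. Define $D_C$ and $N_C$ by
$$\det\big(I-(I-zS-E_C(z))^{-1}(zF+w\,u\otimes v(z))\big)=D_C(z)+wN_C(z).\tag{14}$$
Since $E_C=O(z^{n_0})$, the pair $(D_C,N_C)$ lies in $\mathcal X(\delta,n_0)$ when $n_0$ is large.

This pair depends continuously on $C$. Indeed, the operators $K_n$ are uniformly bounded, and $K_n\varphi$ is continuous in $C$ for smooth $\varphi$. So $E_C(z)$, and hence the Neumann series in (14), is strongly continuous in $(C,z)$. The determinant involves only finitely many matrix coefficients of that series.

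Composing $C\mapsto(D_C,N_C)$ with the map of Lemma 12 gives a continuous self-map of $\mathcal C$. By Brouwer's theorem it has a fixed point $C$. For this $C$, the function $D_C+CN_C$ satisfies conclusions (b) and (c) of Lemma 12.

*Identification of the poles.* Put
$$\mathcal M(z)=I-zL-\sum z^nK_n=(I-zS-E_C)-zF-C(z)\,u\otimes v(z).$$
By Lemma 10, $I-zL_g$ differs from $\mathcal M(z)$ by invertible holomorphic factors. So it is Fredholm for $|z|<R''$. By (F2), the poles of $g$ there are the zeros of $D_C+CN_C$, with multiplicity.

For small $\varepsilon$, Lemma 12 now gives the required locations and multiplicities. In the first case, the number of poles in the annulus drops because of (12). The pole $z=1$ is simple for every map in $\mathcal A(M)$, so it is also preserved.

Finally, differentiating (14) at $w=C(z)$ gives
$$\langle v(z),\mathcal M(z)^{-1}u\rangle=-\frac{N_C}{D_C+CN_C}.$$
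For small $\delta$, the function $N_C$ does not vanish at the zeros of $PP_*$. At each of them, $\mathcal M^{-1}$ therefore has a pole whose order is at least the multiplicity. So these poles of $g$ are cyclic. The claims about closeness and support follow from (8), for large $n_0$. ∎

**Proof of Theorem 2.** Put $R_0=1/\rho$. Choose $R_j\uparrow\infty$ with
$$R_{j+1}<R_j\max(\theta_p,J/R_0)^{-1/2},$$
such that no $1/R_j$ is the modulus of an element of $Z$. Choose nondecreasing integers $r_j\to\infty$ with $r_0=r$ and $R_j>1/\rho_{r_j}(p)$.

Start with $g_0=f$. Obtain $g_{j+1}$ from $g_j$ by Proposition 13, using the radii $R_j,R_{j+1}$, the exponent $r_j$, and the points $1/\lambda$, $\lambda\in Z$, that lie in this annulus. Given $\varepsilon>0$, require that $g_{j+1}$ be $2^{-j}\varepsilon$-close to $g_j$ in $C^{r_j}$, and that the inner poles move by less than $2^{-j}\varepsilon$. All the maps $g_j$ have the same germ at $p$.

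Once a pole has been placed, it is cyclic and never moves again. The same is true of the cyclic poles of $f$ in $|z|<R_0$. For small $\varepsilon$, the maps $g_j$ converge in $C^\infty$ to some $g\in\mathcal A(M)$. By Lemma 6(b), applied at $g$, the poles of $g$ are the limits of those of $g_j$. This proves all three assertions. ∎

## 7. Proof of Theorem 1

On a surface, $\rho_1(p)=1/\Lambda_p$. We therefore need starting maps with $\Lambda_p$ close to $1$ whose nontrivial resonances have modulus less than $1/\Lambda_p$. We use Blaschke maps of the kind studied in [SBJ1, SBJ2, PS, Sh], and prove the required bound directly.

By the theory of continued fractions, $A$ is conjugate in $\mathrm{GL}_2(\mathbb Z)$ to
$$\pm\prod_{i=1}^k\begin{pmatrix}m_i&1\\1&0\end{pmatrix},\qquad k\ge1,\ m_i\ge1.$$
We may assume that $A$ has this form. View $\mathbb T^2$ as $\{|z|=|w|=1\}\subset\mathbb C^2$. For $t>0$ put
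$$b_m(z)=\Big(\frac{z+e^{-t/m}}{1+e^{-t/m}z}\Big)^m,\qquad F_m(z,w)=(b_m(z)w,\,z),\qquad\iota(z,w)=(1/z,1/w).$$
The involution $\iota$ commutes with each $F_m$. Let $f_t=F_{m_1}\circ\dots\circ F_{m_k}$, composed with $\iota$ if the sign is negative. This map is homotopic to $A$ and fixes $p=(1,1)$.

**Lemma 14.** *We have $f_t\in\mathcal A(\mathbb T^2)$ and $\Lambda_p\le e^{kt/4}$. Every $\lambda\in\operatorname{Res}_0(f_t)$ satisfies $|\lambda|\le e^{-kt/2}$.*

*Proof.* In angular coordinates,
$$DF_m=\begin{pmatrix}|b_m'|&1\\1&0\end{pmatrix},\qquad |b_m'|>0.$$
So $f_t$ preserves area. The map $G=f_t^2$ is a composition of $2k$ maps $F_m$, and $DG$ has positive entries and determinant $1$. By the cone criterion, $f_t$ is Anosov and $E^u$ is spanned by vectors with positive coordinates.

At $p$ we have $b_m'(1)=m\tanh(t/2m)\le t/2$. Hence $\|DF_m(p)\|=e^{\operatorname{arsinh}(b_m'(1)/2)}\le e^{t/4}$, which gives $\Lambda_p\le e^{kt/4}$.

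The map $G$ is holomorphic near the closed bidisc, maps it into itself, and fixes $0$, with $DG(0)=e^{-kt}I$. Fix $q\in(e^{-kt},1)$. For small $\delta$, the iterate $G^n$ maps the bidisc of radius $\delta$ into the bidisc of radius $\delta q^n$.

Write $e_\alpha=z^{\alpha_1}w^{\alpha_2}$ and $|\alpha|=|\alpha_1|+|\alpha_2|$. Let $c_n(\alpha,\beta)$ be the $\beta$-th Fourier coefficient of $e_\alpha\circ G^n$. For $0\ne\alpha\in\mathbb Z_{\ge0}^2$, it vanishes unless $\beta\in\mathbb Z_{\ge0}^2$, and
$$|c_n(\alpha,\beta)|\le\delta^{-|\beta|}(\delta q^n)^{|\alpha|},\qquad|c_n(\alpha,\beta)|\le Cq^n(1+|\beta|)^C.\tag{15}$$

The first bound is Cauchy's estimate. For the second, choose $c>0$ such that $\max_{|z|\le\varrho}|b_{m_i}|=b_{m_i}(\varrho)\le\varrho^c$ for $\delta\le\varrho\le1$ and all $i$. Then $G$ maps the bidisc of radius $\varrho$ into that of radius $\varrho^{1+c}$. So the bidisc of radius $e^{-1/(1+|\beta|)}$ enters the bidisc of radius $\delta$ after $O(\log(2+|\beta|))$ steps. Cauchy's estimate on the former gives the second bound.

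By conjugation, (15) also holds with the negative quadrant in place of the positive one. The map $\sigma(z,w)=(1/w,z)$ satisfies $\sigma F_m^{-1}\sigma^{-1}=\iota F_m$. Hence $\sigma G^{-1}\sigma^{-1}$ is again a composition of $2k$ maps $F_m$. After decreasing $\delta$, the first bound in (15) therefore holds for the Fourier coefficients of $e_\alpha\circ G^{-n}$ whenever $\alpha_1\alpha_2<0$.

Now suppose that $\lambda\neq1$ is a resonance with $|\lambda|^2>q$. Let $U\ne0$ be an eigenvector; it lies in $H_s$ for all large $s$. Its wavefront set is closed and invariant, and it is disjoint from $E^-$ by (4). Backward iterates of a covector outside $E^+$ approach $E^-$ in direction. Hence
$$\operatorname{WF}(U)\subset E^+\setminus0\subset\{\xi_1\xi_2<0\},$$
and $\langle U,e_\beta\rangle$ decreases rapidly on $\{\beta_1\beta_2\ge0\}$.

For $\alpha\ne0$ with $\alpha_1\alpha_2\ge0$, the second bound in (15) gives
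$$\lambda^{2n}\langle U,e_\alpha\rangle=\langle U,e_\alpha\circ G^n\rangle=O(q^n).$$
So $\langle U,e_\alpha\rangle=0$. Also $\langle U,1\rangle=0$, since $\lambda\ne1$. Thus $U=\sum_{\alpha_1\alpha_2<0}U_\alpha e_\alpha$, with polynomially bounded coefficients. By the bound for $G^{-n}$, each Fourier coefficient of $\lambda^{2n}U=U\circ G^{-n}$ is $O(q^n)$. So $U=0$, a contradiction. Finally, let $q\downarrow e^{-kt}$. ∎

**Proof of Theorem 1.** Necessity was recalled in the introduction. Let $Z$ be admissible. Choose $t>0$ so small that $Z\subset\{|\lambda|<e^{-kt/2}\}$, and take $\rho\in(e^{-kt/2},e^{-kt/4})$. By Lemma 14, $\rho<\rho_1(p)$, and $1$ is the only resonance of $f_t$ of modulus at least $\rho$. Theorem 2 with $r=1$ gives $g\in\mathcal A(\mathbb T^2)$, $C^1$-close to $f_t$, with $\operatorname{Res}_0(g)=Z$. ∎

## 8. Proofs of the corollaries

**Corollary 3.** Take $f_t=F_1\circ F_1$. As $t\to\infty$, it converges in $C^\infty$ to the cat map $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Its nontrivial resonances have modulus at most $e^{-t}$. For any given $r$, this is less than $\rho_r(p)$ when $t$ is large. Theorem 2 gives $g$, arbitrarily $C^r$-close to $f_t$, with $\operatorname{Res}_0(g)=\emptyset$ and $Dg_p=D(f_t)_p$. This matrix has determinant $1$ and trace $2+\tanh^2(t/2)$, so
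$$|\det(I-Dg_p)|=\tanh^2(t/2)<1.$$

The dynamical determinant
$$d_g(z)=\exp\Big(-\sum_{n\ge1}\frac{z^n}n\sum_{g^nx=x}\frac1{|\det(I-Dg^n_x)|}\Big)$$
extends to an entire function whose zeros are the poles of $g$, with multiplicity [BT, Theorem 1.5]. So its only zero is a simple zero at $1$.

The resonances of an Anosov flow are the zeros of its dynamical determinant [GLP, DZ1]. For the suspension of $g$, this determinant is $d_g(e^{i\mu})$. The resonances are therefore the points of $2\pi\mathbb Z$, and they are simple. By Poisson summation, the left side of (1) is the sum of unit masses at the positive integers. The right side has mass at least $\coth^2(t/2)>1$ at time $1$. ∎

**Corollary 4.** For density, apply Theorem 2 with $Z=\emptyset$ and $r$ arbitrary.

For each $k$, consider the maps that have more than $k\mathcal N(\rho)$ nontrivial resonances of modulus greater than $\rho$, for some $\rho<1/k$. This set is open by Lemma 6(b) and dense by Theorem 2. Intersect over $k$. ∎

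**Corollary 5.** (a) As a map tends to the automorphism in $C^\infty$, its nontrivial resonances tend to $0$, by Lemma 6(b). The fixed point persists, and $\rho_r(p)$ stays bounded below. Apply Theorem 2 with $Z=\emptyset$.

(b) Let $X$ be the Hilbert space of mean-zero functions on $\mathbb T^2$ with $\sum_\alpha|\hat\varphi(\alpha)|^2e^{2|\alpha|}<\infty$. Let $m_n(g)$ be the norm of the bilinear form $\langle L_g^n\varphi,\psi\rangle$ on $X$. It is lower semicontinuous in $g$ for the $C^0$ topology. Since $X\oplus\mathbb C$ is dense in $C^\infty$, a map with a nontrivial resonance has $\limsup m_n^{1/n}>0$.

Starting from the cat map, use Theorem 2 repeatedly to construct maps $g_j$ with $\operatorname{Res}_0(g_j)=\{\rho_j(p)/2\}$. At each step, $g_{j+1}$ can be taken arbitrarily $C^j$-close to $g_j$. After constructing $g_j$, choose $n_j$ with $m_{n_j}(g_j)>2ja_{n_j}$. Make all later perturbations so small that the $g_j$ converge in $\mathcal A(\mathbb T^2)$ to a map $g$ with $m_{n_j}(g)\ge ja_{n_j}$ for all $j$.

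By Lemma 6(b), $\operatorname{Res}_0(g)=\emptyset$. The uniform boundedness principle gives $\varphi,\psi\in X$ with $\sup_n|\langle L_g^n\varphi,\psi\rangle|/a_n=\infty$. ∎

## References

[Ad] A. Adam, *Generic non-trivial resonances for Anosov diffeomorphisms*, Nonlinearity 30 (2017).

[BT] V. Baladi, M. Tsujii, *Dynamical determinants and spectrum for hyperbolic diffeomorphisms*, Contemp. Math. 469 (2008).

[DZ1] S. Dyatlov, M. Zworski, *Dynamical zeta functions for Anosov flows via microlocal analysis*, Ann. Sci. Éc. Norm. Supér. 49 (2016).

[DZ2] S. Dyatlov, M. Zworski, *Mathematical Theory of Scattering Resonances*, AMS, 2019.

[FR] F. Faure, N. Roy, *Ruelle–Pollicott resonances for real analytic hyperbolic maps*, Nonlinearity 19 (2006).

[FRS] F. Faure, N. Roy, J. Sjöstrand, *Semi-classical approach for Anosov diffeomorphisms and Ruelle resonances*, Open Math. J. 1 (2008).

[GL] S. Gouëzel, C. Liverani, *Banach spaces adapted to Anosov systems*, Ergodic Theory Dynam. Systems 26 (2006).

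[GLP] P. Giulietti, C. Liverani, M. Pollicott, *Anosov flows and dynamical zeta functions*, Ann. of Math. 178 (2013).

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer.

[J1] M. Jézéquel, *Local and global trace formulae for smooth hyperbolic diffeomorphisms*, J. Spectr. Theory 10 (2020).

[J2] M. Jézéquel, *Global trace formula for ultra-differentiable Anosov flows*, Comm. Math. Phys. 385 (2021).

[J3] M. Jézéquel, *Distribution of Ruelle resonances for real-analytic Anosov diffeomorphisms*, Ann. H. Lebesgue 7 (2024).

[J4] M. Jézéquel, *Properties of resonant states for generic smooth expanding maps*, arXiv:2607.25686.

[JZ] L. Jin, M. Zworski, *A local trace formula for Anosov flows*, with appendices by F. Naud, Ann. Henri Poincaré 18 (2017).

[KH] A. Katok, B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems*, Cambridge University Press, 1995.

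[LMM] R. de la Llave, J. M. Marco, R. Moriyón, *Canonical perturbation theory of Anosov systems and regularity results for the Livšic cohomology equation*, Ann. of Math. 123 (1986).

[PS] M. Pollicott, B. Sewell, *Explicit examples of resonances for Anosov maps of the torus*, Nonlinearity 36 (2023).

[SBJ1] J. Slipantschuk, O. F. Bandtlow, W. Just, *Complete spectral data for analytic Anosov maps of the torus*, Nonlinearity 30 (2017).

[SBJ2] J. Slipantschuk, O. F. Bandtlow, W. Just, *Resonances for rational Anosov maps on the torus*, arXiv:2211.05925.

[Sh] E. Shchetka, *Mixing rates for analytic observables: toral endomorphisms and Anosov Blaschke deformations*, arXiv:2610.19019.

[YBL] D. C. Youla, J. J. Bongiorno, C. N. Lu, *Single-loop feedback-stabilization of linear multivariable dynamical plants*, Automatica 10 (1974).
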